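\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\din}{\partial^{\mathrm{in}}}
\newcommand{\dout}{\partial^{\mathrm{out}}}
\newcommand{\ta}{\textup{two-arms}}

\begin{document}

\title{A short proof that the two-arms exponent is at least $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cerf proved that the two-arms exponent of critical site percolation on
$\Z^d$ is at least $(2d^2+3d-3)/(4d^2+5d-5)$, a number slightly above
$1/2$. We give a short self-contained proof of a stronger statement: the
exponent is at least $2/3$, for every $d\geq2$ and every value of the
parameter. The new step is to count the intersections between the
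crossing clusters of two independent configurations.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq2$ and let $P_p$ be the law of site percolation on $\Z^d$, under
which the sites are open independently with probability $p$. Let
$\ta(0,n)$ be the event that, in the configuration restricted to the box
$\Lambda(n)=[-n,n]^d$, two distinct open clusters each contain a neighbor
of the origin and reach the boundary of the box. The uniqueness proof of
Aizenman, Kesten and Newman \cite{AKN}, simplified by Gandolfi, Grimmett
and Russo \cite{GGR}, shows that this event has probability
$O(n^{-1/2}\ln n)$. Cerf went beyond the exponent $1/2$ by proving
\cite[Theorem~1.1]{CE} that, at the critical point $p_c$,
\begin{equation}\label{cerf}
\limsup_{n\to\infty}\frac1{\ln n}\ln P_{p_c}\bigl(\ta(0,n)\bigr)
\leq-\frac{2d^2+3d-3}{4d^2+5d-5}.
\end{equation}
Van den Berg and Don \cite{BD} sharpened one ingredient of his proof, the
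lower bound on connection probabilities, and this gives a slightly larger
exponent. Both exponents tend to $1/2$ as $d\to\infty$. Duminil-Copin,
Kozma and Tassion \cite{DKT} adapted Cerf's arguments to get a two-arms
estimate for boxes which is uniform in~$p$. We prove the following result.

\begin{theorem}\label{main}
Let $d\geq2$. There exists a constant $\kappa$, depending only on $d$,
such that
\[
\forall p\in\,]0,1[\,,\ \forall n\geq2\qquad
P_p\bigl(\ta(0,n)\bigr)\leq\kappa\Bigl(\frac{\ln n}{p^2\,n}\Bigr)^{2/3}.
\]
\end{theorem}

This contains \eqref{cerf}, because $0<p_c<1$ and the fraction in
\eqref{cerf} never exceeds $11/21$. In three dimensions, Cerf's exponent
$12/23$ is replaced by $2/3$. Cerf deduces two further theorems from his
estimate. If Theorem~\ref{main} is used in these deductions, the
conditions in \cite[Theorems~1.2 and~1.3]{CE} become $\alpha>3(d^2+d-1)$
and $\alpha>3(3d-1)/2$, respectively. The value $2/3$ is not expected to be
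sharp: the critical exponent is larger than $1$ in the plane (see
\cite{BN}), and it equals $4$ for bond percolation in high dimensions
\cite{KN}.

Let us describe the proof. Write $\pi(n)=P_p(\ta(0,n))$ and $\pi(0)=1$.
Let $\cC$ be the collection of the open clusters in $\Lambda(2n)$ which
cross from $\Lambda(n)$ to the boundary. The classical argument gives
\begin{equation}\label{first}
\pi(3n)^2\leq\frac{c\ln(3n)}{p^2\,n^d}\,E(|\cC|).
\end{equation}
With the trivial bound $|\cC|\leq cn^{d-1}$, this yields the exponent
$1/2$. The idea of bounding $E(|\cC|)$ in turn by two-arms probabilities
is Cerf's. To carry it out, he bounds critical connection probabilities
from below, compares two-arms events for distant and for neighboring sites
by modifying the configuration, covers the boundary of $\Lambda(n)$ with
boxes of an intermediate size, and iterates the resulting inequality.

We replace these steps by one double counting, which gives
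\begin{equation}\label{second}
E(|\cC|)^2\leq c\,n^{2d-3}\sum_{r=0}^{2n}\pi(r).
\end{equation}
Take an independent copy $\cC'$ of $\cC$ and move it by the symmetries of
the lattice. A given cluster of $\cC'$ meets a given cluster of $\cC$ in at
least $n^2$ positions, because both have diameter at least $n$. On the
other hand, in any fixed position, each intersecting pair provides a site
where a path in the second cluster leaves the first cluster for the last
time, and such sites are as rare as two-arms sites. The inequalities
\eqref{first} and \eqref{second} imply the theorem in a few lines. The
proof uses no property of $p_c$, no correlation inequality and no earlier
result on percolation.

Section~\ref{secakn} proves \eqref{first}. It is a compact version of the
argument of \cite{AKN,GGR}, in the form of \cite[Lemma~5.2]{CE}, and the
change of parameter used there is the classical one for lattice animals
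(see \cite[Section~4.2]{GR}). Sections~\ref{secgeo} and~\ref{sectwo} prove
\eqref{second}. Freezing a cluster and using the independence of the sites
away from it is a standard device, which appears in this context in
\cite[Section~7]{CE} and in \cite{DKT}, and we claim no novelty for the
planar fact behind Lemma~\ref{geo}. To our knowledge, the double counting,
the inequality \eqref{second} and the exponent $2/3$ are new.

\section{Basic notation}

We fix $p\in\,]0,1[$ and we write $P$, $E$ for the probability and the
expectation. The letter $c$ denotes a constant which depends only on $d$
and may change from line to line. Paths move between nearest neighbors.
Distances and diameters refer to the supremum norm $\|\cdot\|$. We set
\[
\Lambda(r)=\{x\in\Z^d:\|x\|\leq r\},\qquad
\din\Lambda(r)=\{x\in\Z^d:\|x\|=r\}.
\]
The open clusters in a set $V$ are the connected components of the set of
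the open sites of~$V$. For $r\geq1$, the event $\ta(x,r)$ occurs if two
distinct open clusters in $x+\Lambda(r)$ each contain a neighbor of $x$ and
a site at distance $r$ from $x$. It forces $x$ to be closed, and its
probability is $\pi(r)$. By stopping paths when they first reach distance
$r$ from $x$, we get the following criterion.

\begin{itemize}
\item[(A)] If $V\supset x+\Lambda(r)$ and if two distinct open clusters in
$V$ each contain a neighbor of $x$ and a site at distance at least $r$ from
$x$, then $\ta(x,r)$ occurs.
\end{itemize}
In particular $\pi$ is nonincreasing. We recall that $\pi(0)=1$ and we put
\[
S(r)=\pi(0)+\pi(1)+\cdots+\pi(r).
\]

Until the end of Section~\ref{sectwo}, we fix $n\geq1$ and we set
\[
\Lambda=\Lambda(2n),\qquad
\cC=\bigl\{C\text{ open cluster in }\Lambda:\
C\cap\Lambda(n)\neq\varnothing,\ C\cap\din\Lambda\neq\varnothing\bigr\}.
\]
For $A\subset\Lambda$, let $\dout A$ be the set of the sites of
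$\Lambda\setminus A$ having a neighbor in $A$, and let
$\overline A=A\cup\dout A$. Note that $\overline A\subset\Lambda$. Two more
facts follow from the definitions.

\begin{itemize}
\item[(B)] The event $\{A\in\cC\}$ is either empty, or it is the event that
the sites of $A$ are open and the sites of $\dout A$ are closed.
\item[(C)] A site belongs to $\overline C$ for at most $2d$ clusters
$C\in\cC$.
\end{itemize}

\section{The inequality of Aizenman, Kesten and Newman}\label{secakn}

Let $W=\Lambda(n-1)$. For $A\subset\Lambda$, we define
\begin{gather*}
a(A)=|A\cap W|,\qquad b(A)=|\dout A\cap W|,\\
s(A)=a(A)+b(A),\qquad h(A)=p\,b(A)-(1-p)\,a(A).
\end{gather*}
Let $Z$ be the maximum of $h(C)^2/s(C)$ over the clusters $C\in\cC$ with
$s(C)\geq1$, and let $Z=0$ if there is no such cluster.

\begin{lemma}\label{dev}
We have $E(Z)\leq\frac32\ln|\Lambda|$.
\end{lemma}

\begin{proof}
Fix $a,b\in\{0,\dots,|W|\}$ with $s=a+b\geq1$, and put $q=a/s$. Let $Q$ be
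the product measure with parameter $q$ in $W$ and $p$ elsewhere. If
$a(A)=a$ and $b(A)=b$, then by (B),
\[
Q(A\in\cC)=e^{sI(q)}P(A\in\cC),\qquad
I(q)=q\ln\frac qp+(1-q)\ln\frac{1-q}{1-p},
\]
with $0\ln0=0$. Since $I(p)=I'(p)=0$ and $I''\geq4$, we have
$sI(q)\geq2s(p-q)^2=2h(A)^2/s$. Therefore
\[
\sum_{A:\,a(A)=a,\ b(A)=b}e^{2h(A)^2/s}\,P(A\in\cC)
\leq\sum_{A}Q(A\in\cC)\leq|\Lambda|,
\]
because $|\cC|\leq|\Lambda|$. There are fewer than $|\Lambda|^2$ pairs
$(a,b)$. Summing over them, and adding $1$ for the case $Z=0$, we get
$E(e^{2Z})\leq|\Lambda|^3$. We conclude by Jensen's inequality.
\end{proof}

\begin{proposition}\label{akn}
The inequality \eqref{first} holds for every $n\geq1$.
\end{proposition}

\begin{proof}
For $x\in W$, let $m(x)$ be the number of open clusters in
$\Lambda\setminus\{x\}$ which contain a neighbor of $x$ and meet
$\din\Lambda$. This number is independent of the state of $x$. If $x$ is
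closed, then $x\in\dout C$ for exactly $m(x)$ clusters $C\in\cC$. If $x$ is
open, then it belongs to a cluster of $\cC$ if and only if $m(x)\geq1$.
Hence
\[
E\Bigl(\sum_{C\in\cC}h(C)\Bigr)
=p(1-p)\sum_{x\in W}E\bigl(m(x)-1_{m(x)\geq1}\bigr)
\geq p\sum_{x\in W}P\bigl(x\text{ closed},\ m(x)\geq2\bigr).
\]
Since $\Lambda\subset x+\Lambda(3n)$, the event $\ta(x,3n)$ implies that
$x$ is closed and $m(x)\geq2$. So the right-hand side is at least
$p\,|W|\,\pi(3n)$. On the other hand, by the Cauchy--Schwarz inequality
and~(C),
\[
\sum_{C\in\cC}h(C)\leq\sqrt Z\,\sum_{C\in\cC}\sqrt{s(C)}
\leq\sqrt{Z}\,\sqrt{2d\,|W|\,|\cC|}.
\]
We take expectations and we apply the Cauchy--Schwarz inequality again:
\[
\bigl(p\,|W|\,\pi(3n)\bigr)^2\leq2d\,|W|\,E(Z)\,E(|\cC|).
\]
Now \eqref{first} follows from Lemma~\ref{dev} and from $|W|\geq n^d$.
\end{proof}

\section{Intersections of two connected sets}\label{secgeo}

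Let $\cG$ be the group of the maps $g(x)=\sigma x+t$, where $t\in\Z^d$ and
$\sigma$ is one of the $2^dd!$ linear maps which permute the coordinates
and change some of their signs.

\begin{lemma}\label{geo}
Let $A,B$ be connected subsets of $\Z^d$ of diameter at least $n$. There
are at least $n^2$ maps $g\in\cG$ such that $A\cap gB\neq\varnothing$.
\end{lemma}

\begin{proof}
The set $A$ contains a path whose displacement $(u_1,\dots,u_d)$, from its
first site to its last, has norm at least $n$. Renumbering the coordinates,
we may assume that $|u_1|\geq n$. We then choose $\sigma$ so that
$\sigma B$ contains a path whose displacement $(v_1,\dots,v_d)$ satisfies
\[
|v_2|\geq n,\qquad u_1v_2\geq0\geq u_2v_1.
\]
Projecting on the first two coordinates, we get two paths $\alpha,\beta$ in
$\Z^2$, with displacements $u=(u_1,u_2)$ and $v=(v_1,v_2)$. The subgroup
$L=\Z u+\Z v$ of $\Z^2$ has index $u_1v_2-u_2v_1\geq n^2$.

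Let $w\in\Z^2$. The sets $\alpha+\Z u$ and $w+\beta+\Z v$ are doubly
infinite periodic paths, with linearly independent directions $u$ and $v$.
For $M$ large, the first one crosses the parallelogram
$[-M,M]u+[-M,M]v$ between two opposite sides, and the second one crosses it
between the two other sides. So they intersect, and since they are made of
edges of $\Z^2$, they share a site. This means that $w\in\alpha-\beta+L$,
where $\alpha-\beta=\{x-y:x\in\alpha,\,y\in\beta\}$.

Thus $\alpha-\beta$ meets every coset of $L$, and
$|A-\sigma B|\geq|\alpha-\beta|\geq n^2$. For each $t\in A-\sigma B$, the
set $\sigma B+t$ meets $A$.
\end{proof}

\section{Two independent configurations}\label{sectwo}

Let $\omega,\omega'$ be two independent configurations with law $P$, and
let $\cC,\cC'$ be their collections of crossing clusters. For $g\in\cG$, we
define
\[
N(g)=\bigl|\{(C,C')\in\cC\times\cC':C\cap gC'\neq\varnothing\}\bigr|.
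\]

\begin{lemma}\label{pairs}
For every $g\in\cG$, we have $E(N(g))\leq4d\,|\din\Lambda|\,S(2n)$.
\end{lemma}

\begin{proof}
Let $t=g(0)$. The configuration $\omega''=\omega'\circ g^{-1}$ has law $P$
and is independent of~$\omega$. The sets $gC'$, $C'\in\cC'$, are distinct
open clusters of $\omega''$ in $t+\Lambda$, and they all meet
$t+\din\Lambda$. For $z$ in $D=\Lambda\cap(t+\Lambda)$, we put
\[
r(z)=\min\bigl(2n-\|z\|,\ 2n-\|z-t\|\bigr),
\]
so that $z+\Lambda(r(z))\subset D$. Let $A\subset\Lambda$ and let $\eta$ be
a configuration. We say that a site $z\in\overline A\cap D$ is an
\emph{exit} of $A$ in $\eta$ if
\begin{itemize}
\item either $r(z)=0$,
\item or $r(z)\geq1$, $z\in\dout A$, and some $\eta$-open path in
$\Lambda\setminus\overline A$ joins a neighbor of $z$ to a site at distance
$r(z)$ from $z$.
\end{itemize}
Let $X(A,\eta)$ be the number of exits. It depends only on the states in
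$\eta$ of the sites outside~$\overline A$.

We claim that every cluster $gC'$ which meets $A$ contains an exit of $A$
in $\omega''$. Take a path in $gC'$ from $A$ to $t+\din\Lambda$, and let
$z$ be its last site in $\overline A$. Then $z\in D$, and we are done if
$r(z)=0$. Suppose that $r(z)\geq1$. The path ends at distance at least
$r(z)$ from $z$. Its portion after $z$, stopped when it first reaches
distance $r(z)$ from $z$, lies in $\Lambda\setminus\overline A$. In
particular $z$ has a neighbor in $\Lambda\setminus\overline A$, so
$z\notin A$ and $z\in\dout A$. This proves the claim.

The clusters $gC'$ are disjoint, so at most $X(A,\omega'')$ of them meet
$A$. Moreover, by (B), the event $\{A\in\cC\}$ is independent of
$X(A,\omega)$, which has the same law as $X(A,\omega'')$. We can therefore
replace $\omega''$ by $\omega$:
\[
E(N(g))\leq\sum_{A\subset\Lambda}P(A\in\cC)\,E\bigl(X(A,\omega'')\bigr)
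=\sum_{A\subset\Lambda}E\bigl(1_{A\in\cC}\,X(A,\omega)\bigr)
=E\Bigl(\sum_{C\in\cC}X(C,\omega)\Bigr).
\]
Let $z$ be an exit in $\omega$ of a cluster $C\in\cC$, with $r(z)\geq1$.
The cluster $C$ contains a neighbor of $z$, and it meets $\din\Lambda$,
which is at distance at least $r(z)$ from $z$. The path in the definition
of an exit lies in another open cluster in $\Lambda$. By (A), the event
$\ta(z,r(z))$ occurs. Using (C) and the convention $\pi(0)=1$, we obtain
\[
E(N(g))\leq2d\sum_{z\in D}\pi(r(z)).
\]
Finally, for $0\leq r\leq2n$, a site with $r(z)=r$ belongs to
$\din\Lambda(2n-r)$ or to its translate by~$t$. There are at most
$2|\din\Lambda|$ such sites.
\end{proof}

\begin{proposition}\label{count}
The inequality \eqref{second} holds for every $n\geq1$.
\end{proposition}

\begin{proof}
The clusters of $\cC$ and $\cC'$ have diameter at least $n$. Applying
Lemma~\ref{geo} to each pair $(C,C')$, we get
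\[
n^2\,|\cC|\,|\cC'|\leq\sum_{g\in\cG}N(g).
\]
We have $N(g)=0$ unless $g(0)\in\Lambda(4n)$, which leaves at most $cn^d$
maps $g$. Taking expectations and using Lemma~\ref{pairs}, we conclude that
$n^2E(|\cC|)^2\leq c\,n^d\,n^{d-1}S(2n)$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We square \eqref{first} and we insert \eqref{second}. The dimension
disappears from the exponent:
\[
\forall n\geq1\qquad
\pi(3n)^4\leq\frac{c\,(\ln(3n))^2}{p^4\,n^3}\,S(2n).
\]
Let now $3\leq r\leq n$. We apply this inequality to $\lfloor r/3\rfloor$.
Since $\pi$ is nonincreasing and $S$ is nondecreasing, we obtain
\[
\pi(r)\leq\frac cp\,(\ln n)^{1/2}\,S(n)^{1/4}\,r^{-3/4}.
\]
We sum over $r$. The terms $r=0,1,2$ contribute at most $3$ to $S(n)$, and
they are absorbed in the constant because $S(n)\geq1$. Thus
\[
\forall n\geq2\qquad S(n)\leq\frac cp\,(\ln n)^{1/2}\,S(n)^{1/4}\,n^{1/4},
\]
that is, $S(n)\leq c\,p^{-4/3}(\ln n)^{2/3}\,n^{1/3}$. Since
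$\pi(n)\leq S(n)/n$, the theorem follows. \qed

\end{document}
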